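\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\F{\mathbb F}
\def\D{\mathcal D}
\def\e{\varepsilon}
\DeclareMathOperator{\co}{co}

\title{The exact modulus of stability for sumsets in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\subset\R^n$ have positive finite measure, and write $|A+A|=(1+\delta)|2A|$.
We prove that, whenever $\delta<2^{-n}$, the measure of the difference between $A$ and its convex hull is at most $\bigl(1-(1-2^n\delta)^{1/n}\bigr)|A|$.
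This bound is attained in every dimension and for every such $\delta$, and no bound exists for $\delta\ge 2^{-n}$.
\end{abstract}

\section{Introduction}

For $A,B\subset\R^n$ and $c>0$, put $A+B:=\{a+b:a\in A,\ b\in B\}$ and $cA:=\{ca:a\in A\}$.
We write $|A|$ for the outer Lebesgue measure of $A$ and $\co(A)$ for its convex hull.
To a measurable set with $0<|A|<\infty$ we attach the two numbers
$$
\delta(A):=\frac{|A+A|}{|2A|}-1,\qquad u(A):=\frac{|\co(A)\setminus A|}{|A|}.
$$
The \emph{deficit} $\delta(A)$ is nonnegative, and it vanishes exactly when $u(A)$ does.
How large can $u(A)$ be when $\delta(A)$ is given?

On the line, the answer is the continuous form of Freiman's $3k-4$ theorem \cite{freiman}; see \cite[Theorem 1.1]{FJ}.

\begin{theorem}\label{thm:1d}
If $A\subset\R$ is measurable and $0<|A|<\infty$, then $2\delta(A)\ge\min\{u(A),1\}$.
\end{theorem}

For $n\ge2$, Christ \cite{christ} showed that $u(A)\to0$ as $\delta(A)\to0$.
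The first quantitative estimate is due to Figalli and Jerison \cite{FJ}, who proved that
$$
u(A)\le C_n\,\delta(A)^{\alpha_n},\qquad \alpha_n=\frac1{8\cdot16^{n-2}n!(n-1)!},
$$
when $\delta(A)$ is below a dimensional constant.
The optimal exponent is $1$.
This was shown by the same authors for $n\le3$ \cite{FJ2}, and by van Hintum, Spink and Tiba for all $n$ \cite{vHST}.
The latter paper gives $u(A)\le2(4n)^{5n}\delta(A)$ for small deficit, together with an example in which $u(A)/\delta(A)=2^n/n$.
In \cite{vHST2} the constant $2^n/n$ was proved to be optimal for subgraphs of functions when $n\le4$.
Van Hintum and Keevash \cite{vHK} showed that a linear estimate, with some dimensional constant, persists in the whole range $\delta(A)<2^{-n}$.
Linear estimates for two different sets were obtained by Figalli, van Hintum and Tiba \cite{FvHT}.

Our main result determines the exact relation between the two quantities.

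\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $A\subset\R^n$ be measurable with $0<|A|<\infty$. Then
\begin{equation}\label{eq:main}
2^n\delta(A)\ge1-\bigl(1-u(A)\bigr)_+^n.
\end{equation}
In particular, if $\delta(A)<2^{-n}$, then
\begin{equation}\label{eq:main2}
\frac{|\co(A)\setminus A|}{|A|}\le1-\bigl(1-2^n\delta(A)\bigr)^{1/n}.
\end{equation}
For every $u\in[0,\infty)$ there is a compact set with $u(A)=u$ for which \eqref{eq:main} is an equality.
\end{theorem}

For $n=1$, inequality \eqref{eq:main} is Theorem \ref{thm:1d}.
Comparing geometric and harmonic means in \eqref{eq:main2} gives
$$
u(A)\le\frac{2^n\delta(A)}{n-(n-1)2^n\delta(A)}\qquad\text{for }\delta(A)<2^{-n}.
$$
Thus the best constant in the linear estimate is $2^n/n$ in the limit of small deficit, and $2^n$ over the whole range.

The last assertion of the theorem is easy to check.
Let $e_1,\dots,e_n$ be the standard basis, and set
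\begin{equation}\label{eq:example}
D:=\co\Bigl\{0,e_1,\dots,e_{n-1},\frac{e_n}{1+u}\Bigr\},\qquad A:=D\cup\{e_n\}.
\end{equation}
Then $u(A)=u$, and $A+A=2D\cup(e_n+D)\cup\{2e_n\}$.
The part of $2D$ in $\{x_n\ge1\}$ lies in $e_n+D$ and has measure $(1-u)_+^n|D|$.
Hence $|A+A|=\bigl(2^n+1-(1-u)_+^n\bigr)|A|$.
Taking $u$ large shows that $u(A)$ cannot be bounded once $\delta(A)$ reaches $2^{-n}$.

The proof of \eqref{eq:main} has two parts.
The first replaces $A$ by a set whose convex hull is a simplex, keeping $u(A)$ fixed and not increasing $\delta(A)$.
This step is algebraic, and it uses the construction behind Newton--Okounkov bodies \cite{KK,LM}.
It is known that a complete intersection flag turns such a body into a simplex \cite{AKL,seppanen}.
We work in characteristic $p$, where the Frobenius map forces the vertices of that simplex to belong to the new set.
(Valuations and Frobenius powers were combined, for other purposes, in \cite{HJ}.)
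The second part is variational.
In the simplex, compressions produce an extremal set, and two deformations of that set identify it with \eqref{eq:example}.
Neither part uses an earlier stability estimate.

Section \ref{sect:compress} deals with compressions, Section \ref{sect:reduction} with the reduction to the simplex, and Section \ref{sect:main} with the proof of Theorem \ref{thm:main}.
Two auxiliary lemmas are proved in Appendix A.

\section{Compressions in the simplex}\label{sect:compress}

Set $e_0:=0$, $V:=\{e_0,\dots,e_n\}$ and $T:=\co(V)$.
For $x\in T$ put $x_0:=1-x_1-\dots-x_n$.
The circle $\T:=\R/\Z$ has measure $1$.
For compact sets $X\subset T\times\T$ and $D\subset T$, define
$$
N(X):=\bigl|(X+X)\cup\bigl(X+(V\times\{0\})\bigr)\bigr|,\qquad
N(D):=N(D\times\T)=\bigl|(D\cup V)+(D\cup V)\bigr|.
$$

We use Kneser's theorem \cite{kneser}: nonempty compact subsets $Y_1,Y_2$ of a compact connected abelian group $G$ satisfy $|Y_1+Y_2|\ge\min\{|G|,|Y_1|+|Y_2|\}$.
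The next lemma follows an argument of Ruzsa \cite{ruzsa}; compare \cite[Lemma 2.1]{vHK}.

\begin{lemma}\label{lem:fibre}
Let $Y_1,Y_2,Z\subset[0,1]\times\T$ be compact, with $Y_1$ and $Y_2$ nonempty, and put $h:=|Y_1|+|Y_2|$.
If a compact set $S\subset\R\times\T$ contains $Y_1+Y_2$, $Z$ and $Z+(1,0)$, then
$$
|S|\ge\max\bigl\{h,\ \min\{1,h\}+|Z|\bigr\}.
$$
\end{lemma}

\begin{proof}
Kneser's theorem in $(\R/2\Z)\times\T$ gives $|S|\ge h$.
Let $\pi$ be the projection onto $\T^2$.
Every point of $\pi(Z)$ has at least two preimages in $S$, so $|S|\ge|\pi(S)|+|Z|$.
Finally, $|\pi(S)|\ge\min\{1,h\}$ by Kneser's theorem in $\T^2$.
\end{proof}

Compressions are a standard tool for sumsets \cite{BL,GT}.
The feature that matters here is that the vertices are left in place.

\begin{definition}
Let $0\le i<j\le n$ and $\xi:=e_j-e_i$.
For a compact set $X\subset T\times\T$ and $y$ in the hyperplane $\{y_j=0\}$, put $X_y:=\{(t,\theta):(y+t\xi,\theta)\in X\}$.
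The \emph{compression} of $X$ is
$$
C_{ij}X:=\{y+t\xi:X_y\ne\emptyset,\ 0\le t\le|X_y|\}.
$$
For $D\subset T$ we write $C_{ij}D:=C_{ij}(D\times\T)$.
\end{definition}

\begin{lemma}\label{lem:compress}
The set $C_{ij}X$ is a compact subset of $T$, with $|C_{ij}X|=|X|$ and $N(C_{ij}X)\le N(X)$.
\end{lemma}

\begin{proof}
We have $X_y\subset[0,y_i]\times\T$, and $y\mapsto|X_y|$ is upper semicontinuous.
With Fubini's theorem, this gives all but the last assertion.

We compare the sets defining $N(X)$ and $N(C_{ij}X)$ over a point $z$ with $z_j=0$.
Let $h$ be the largest of the numbers $|X_y|+|X_{y'}|$ with $y+y'=z$, and $|X_{z-e_l}|$ with $l\ne j$, where only nonempty fibres are considered.
(If there are no such numbers, both sets are empty over $z$.)
Put $Z:=X_{z-e_i}$.
Since $e_j=e_i+\xi$, after compression the fibre over $z$ is contained in $[0,h]\cup[1,1+|Z|]$.
This set has measure $\max\{h,\min\{1,h\}+|Z|\}$.
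Before compression, the fibre contains $Z$, $Z+(1,0)$, and a sum $Y_1+Y_2$ with $|Y_1|+|Y_2|=h$, where possibly $Y_2=\{(0,0)\}$.
Apply Lemma \ref{lem:fibre} and integrate in $z$.
\end{proof}

A subset of $[0,\infty)^n$ is a \emph{down-set} if it is closed under decreasing any of the coordinates $x_1,\dots,x_n$.
Let $\D$ be the family of nonempty compact down-sets in $T$.

\begin{lemma}\label{lem:down}
Applying $C_{01},\dots,C_{0n}$ in turn to a nonempty compact set gives an element of $\D$.
The family $\D$ is compact in the Hausdorff metric.
Convergence in $\D$ implies $L^1$ convergence of characteristic functions, and $N$ is continuous on $\D$.
\end{lemma}

\begin{proof}
The set $C_{0j}D$ is closed under decreasing $x_j$.
It is also closed under decreasing $x_l$ if $D$ is, because the fibres of $D$ are then nested.
This proves the first assertion.

A Hausdorff limit $D$ of compact down-sets $D_m$ is a down-set.
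A point outside $D$ is eventually outside $D_m$.
An interior point of $D$ is eventually below a point of $D_m$, hence in $D_m$.
The boundary of a down-set is null, since inside the open orthant it meets each line parallel to $(1,\dots,1)$ at most once.
So the characteristic functions converge almost everywhere.
The same applies to the down-sets $D_m+D_m$, which gives the continuity of $N$.
\end{proof}

\section{Reduction to the simplex}\label{sect:reduction}

\begin{proposition}\label{prop:reduction}
Let $A\subset\R^n$ be compact, with $|A|>0$ and $K:=\co(A)$.
Then there is $D\in\D$ such that
$$
\frac{|D|}{|T|}=\frac{|A|}{|K|},\qquad \frac{N(D)}{|T|}\le\frac{|A+A|}{|K|}.
$$
\end{proposition}

We need the linear analogue of Kneser's theorem, due to Hou, Leung and Xiang \cite{HLX} (see also \cite{BSZ}), in the following special case.
Let $L/F$ be a separable field extension of degree $d$ with no proper intermediate field.
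Then nonzero $F$-subspaces $Y_1,Y_2\subset L$ satisfy
\begin{equation}\label{eq:HLX}
\dim Y_1Y_2\ge\min\{d,\ \dim Y_1+\dim Y_2-1\},
\end{equation}
where $Y_1Y_2$ is the span of all products.

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
In Steps 1--4 we assume that $A$ is a finite union of closed unit lattice cubes.
Set $\Omega:=A\cap\Z^n$ and $d:=n!|K|=|K|/|T|\ge n$.
Let $p>d$ be a prime.
The constants in $O(\cdot)$ may depend on $A$, but not on $p$.

\medskip
\textit{Step 1: From sets to spaces of power series.}
Let $k:=\F_p(c_{iv}:0\le i\le n,\ v\in\Omega)$, where the $c_{iv}$ are indeterminates, and define
\begin{equation}\label{eq:fields}
L:=k(x_1,\dots,x_n),\qquad \sigma_i:=\sum_{v\in\Omega}c_{iv}x^v,\qquad t_i:=\frac{\sigma_i}{\sigma_0},\qquad F:=k(t_1,\dots,t_n).
\end{equation}
By Lemma \ref{lem:field}, the extension $L/F$ is separable of degree $d$ and has no proper intermediate field.
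In particular, $t_1,\dots,t_n$ are algebraically independent over $k$.
By separability and Hensel's lemma, the substitution $t_i\mapsto t_i+s_i$ extends to a $k$-algebra homomorphism
$$
\tau:L\to L[[s_1,\dots,s_n]]
$$
such that $\tau(\phi)$ has constant term $\phi$.
We regard $F\subset L$ as constants in this ring.

The ring $\tau(L)[t_1,\dots,t_n]$ contains the $2n$ elements $t_i$ and $s_i$, which are algebraically independent over $k$.
Since $\tau(L)$ has transcendence degree $n$, the constants $t_i$ are algebraically independent over $\tau(L)$.
Therefore $\tau$ sends $k$-linearly independent elements to $F$-linearly independent ones.

For a bounded set $B\subset\R^n$ and $j\in\N$, let $U_j(B)$ be the $F$-span of the series $\tau(x^v/\sigma_0^j)$ with $v\in B\cap\Z^n$.
Then
$$
\dim_FU_j(B)=\#(B\cap\Z^n),\qquad U_j(B)\,U_{j'}(B')\subset U_{j+j'}(B+B'),\qquad 1,s_1,\dots,s_n\in U_1(K).
$$
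We shall use the three spaces
$$
U:=U_p(pA),\qquad U':=U_{2p+n}\bigl(p(A+A)+nK\bigr),\qquad U'':=U_p(pK)\supset U.
$$
In characteristic $p$ we have $\sigma_i^p=\sum_vc_{iv}^px^{pv}$, and $pv\in pA$.
Hence $U$ contains $1$ and $\tau(t_i^p)=t_i^p+s_i^p$, so that
\begin{equation}\label{eq:frob}
1,s_1^p,\dots,s_n^p\in U.
\end{equation}
Moreover,
\begin{equation}\label{eq:prod}
s^\eta\,UU\subset U'\qquad\text{for all }\eta\in\{0,1\}^n.
\end{equation}

\textit{Step 2: Leading terms.}
Order $\N^n$ lexicographically, with $0\in\N$.
For a finite-dimensional $F$-space $W\subset L[[s]]$, let $W[\alpha]\subset L$ consist of the coefficients of $s^\alpha$ in those elements of $W$ that have no term of smaller exponent.
This is an $F$-subspace of $L$, and
$$
\sum_\alpha\dim W[\alpha]=\dim W,\qquad W[\alpha]\,W'[\beta]\subset(WW')[\alpha+\beta].
$$
Put $f(\alpha):=\dim U[\alpha]$ and $g(\alpha):=\dim U'[\alpha]$.
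By \eqref{eq:HLX} and \eqref{eq:prod}, whenever $f(\alpha),f(\beta)\ge1$ and $\eta\in\{0,1\}^n$,
\begin{equation}\label{eq:fg1}
g(\alpha+\beta+\eta)\ge\min\{d,\ f(\alpha)+f(\beta)-1\}.
\end{equation}
By \eqref{eq:frob} and \eqref{eq:prod},
\begin{equation}\label{eq:fg2}
g(\alpha+pe_i)\ge f(\alpha)\qquad\text{for }i=0,\dots,n.
\end{equation}

\textit{Step 3: Almost all leading exponents lie in $pT$.}
Let $Y\subset L$ be the $F$-span of the elements $x^v/\sigma_0$ with $v\in\Omega$.
Since $1\in Y$, the powers $Y^j$ increase, and they are constant for $j\ge d$.
Thus $Y^d$ is a finite-dimensional $F$-subalgebra of $L$, hence a field.
It contains every $x_i$, because $\Omega$ contains the vertices of a unit cube.
So $Y^d=L$, and $U_d(dK)[0]=L$.

Let $I:=\{\alpha\in\N^n:\alpha_1+\dots+\alpha_n\le p-d\}$.
For $\alpha\in I$ we have $s^\alpha U_d(dK)\subset U''$, and so $U''[\alpha]=L$.
Therefore
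$$
\sum_{\alpha\notin I}f(\alpha)\le\dim U''-d\,\#I=p^n|K|-\frac{d\,p^n}{n!}+O(p^{n-1})=O(p^{n-1}).
$$
Counting lattice points, we obtain
\begin{equation}\label{eq:count}
\sum_{\alpha\in I}f(\alpha)=p^n|A|+O(p^{n-1}),\qquad \sum_\alpha g(\alpha)=p^n|A+A|+O(p^{n-1}).
\end{equation}

\textit{Step 4: Back to sets.}
Let $Q_\alpha:=p^{-1}(\alpha+[0,1]^n)$.
This cube lies in $T$ when $\alpha\in I$.
Define the following subsets of $\R^n\times\T$:
$$
X:=\bigcup_{\alpha\in I,\ f(\alpha)\ge1}Q_\alpha\times\Bigl[0,\frac{f(\alpha)-1}d\Bigr],\qquad
X':=\bigcup_{g(\alpha)\ge1}Q_\alpha\times\Bigl[0,\frac{g(\alpha)}d\Bigr].
$$
By \eqref{eq:fg1} and \eqref{eq:fg2}, the set $X'$ contains both $X+X$ and $X+(V\times\{0\})$.
Since $d|T|=|K|$ and $\#I\le p^n|T|$, it follows from \eqref{eq:count} that
\begin{equation}\label{eq:approx}
\Bigl|\frac{|X|}{|T|}-\frac{|A|}{|K|}\Bigr|\le\frac1d+O\Bigl(\frac1p\Bigr),\qquad
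\frac{N(X)}{|T|}\le\frac{|X'|}{|T|}\le\frac{|A+A|}{|K|}+O\Bigl(\frac1p\Bigr).
\end{equation}
By Lemmas \ref{lem:compress} and \ref{lem:down}, we may replace $X$ by an element of $\D$ and keep the bounds on $|X|$ and $N(X)$.

\medskip
\textit{Step 5: General compact sets.}
Let $A_j$ be the union of the closed cubes of the grid $j^{-1}\Z^n$ that meet $A$.
Since $A$ is compact, the measures of $A_j$, $A_j+A_j$ and $\co(A_j)$ converge to those of $A$, $A+A$ and $K$.
Apply Steps 1--4 to $jA_j$, for which $d\to\infty$.
Choose $p$ so large that the terms $O(1/p)$ in \eqref{eq:approx} are at most $1/j$.
By Lemma \ref{lem:down}, a subsequence of the resulting down-sets converges to a set $D$ with the required properties.
\end{proof}

\section{The variational step: Proof of Theorem \ref{thm:main}}\label{sect:main}

For $a,v>0$ define
$$
\Theta(a,v):=(2^n+1)a-\frac{(2a-v)_+^n}{a^{n-1}}.
$$
This function is $C^1$ and homogeneous of degree one.
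Inequality \eqref{eq:main} says that $|A+A|\ge\Theta(|A|,|\co(A)|)$.
It is enough to prove it for compact sets.
Indeed, a measurable set $A$ contains compact sets $A_j$ with $|A_j|\to|A|$.
If $A_j$ also contains the first $j$ points of a countable dense subset of $A$, then $|\co(A_j)|\to|\co(A)|$, even when the limit is infinite.

We argue by contradiction.
In Step 1 we choose a worst counterexample, of the form $D\cup V$.
In Step 2 we lower the vertex $e_n$, and obtain a bound on the section of $D+D$ at height one.
In Step 3 we cut a thin wedge off the bottom of $D$.
In Step 4 we combine the two resulting inequalities to show that $D$ is the simplex in \eqref{eq:example}, which is not a counterexample.

\subsection*{Step 1: Choice of an extremal set}

\subsubsection*{Step 1-a: Existence}
Suppose that
$$
m:=\sup\frac{\Theta(|A|,|\co(A)|)-|A+A|}{|\co(A)|}>0,
$$
where the supremum is over compact sets of positive measure.
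Clearly $m\le2^n+1$.
With $\Xi(a,v):=\Theta(a,v)-mv$, every such set satisfies
\begin{equation}\label{eq:barrier}
|A+A|\ge\Xi(|A|,|\co(A)|).
\end{equation}
Apply Proposition \ref{prop:reduction} to a maximizing sequence.
The measures of the resulting down-sets stay away from zero, because $\Theta(a,v)\le(2^n+1)a$ and $m>0$.
By Lemma \ref{lem:down}, there is $a>0$ for which
$$
\D_*:=\{D\in\D:|D|=a,\ N(D)\le\Xi(a,|T|)\}
$$
is nonempty and compact.
By \eqref{eq:barrier} applied to $D\cup V$, every $D\in\D_*$ has $N(D)=\Xi(a,|T|)$.
Let $M:=\partial_a\Xi(a,|T|)$ and $\Lambda:=\partial_v\Xi(a,|T|)$.
By homogeneity,
\begin{equation}\label{eq:euler}
\Xi(a,|T|)=Ma+\Lambda|T|.
\end{equation}

\subsubsection*{Step 1-b: Invariance under compressions}
Among the elements of $\D_*$ that minimize $I_1$, choose one that minimizes $I_2$, where
$$
I_1(D):=\int_D\frac{x_n}{x_0+x_n}\,dx,\qquad I_2(D):=\int_D\sum_{j=1}^njx_j\,dx.
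$$
Call it $D$.
Removing a null set, we may assume that $D$ is the closure of its interior.
We claim that
\begin{equation}\label{eq:stable}
x\in D,\quad 0\le i<j\le n,\quad 0\le r\le x_j\quad\Longrightarrow\quad x-r(e_j-e_i)\in D.
\end{equation}
We refer to this operation as moving mass $r$ from $j$ to $i$.
(It is the continuous form of strong stability for sets of monomials.)

In every direction $e_j-e_i$ with $i<j$, the integrand of $I_1$ is nondecreasing and that of $I_2$ is strictly increasing.
So no compression increases $I_1$ or $I_2$, and $I_2(C_{ij}D)<I_2(D)$ unless $C_{ij}D$ agrees with $D$ up to a null set.
Applying $C_{01},\dots,C_{0n}$ to $C_{ij}D$ gives an element of $\D_*$.
By the choice of $D$, the sets $C_{ij}D$ and $D$ therefore agree up to a null set.
Now let $x$ be interior to $D$, and let $r<x_j$.
Almost every point near $x$ lies in $C_{ij}D$, and hence so does almost every point near $x-r(e_j-e_i)$.
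Since $D$ is closed, it contains $x-r(e_j-e_i)$.
Taking limits gives \eqref{eq:stable}.

In particular $e_n\notin D$.
Otherwise \eqref{eq:stable} would give $D=T$, whereas $N(T)=\Theta(|T|,|T|)>\Xi(|T|,|T|)$.

\subsubsection*{Step 1-c: Notation}
Write points as $(y,t)\in\R^{n-1}\times\R$, and let $\ell(y):=1-y_1-\dots-y_{n-1}$.
Let $V':=\{e_0,\dots,e_{n-1}\}$ and $\Delta:=\co(V')\subset\R^{n-1}$, so that $|\Delta|=n|T|$.
Then
$$
D=\{(y,t):y\in P,\ 0\le t\le f(y)\},
$$
where $P\subset\Delta$ is a compact down-set and $0\le f\le\ell$.

Let $S:=(D+D)\cup(V'+D)$, so that $N(D)=|S\cup(e_n+D)|$.
The projection of $S$ is $\Sigma:=(P+P)\cup(V'+P)$, and its fibres are segments starting at height zero.
Both $D$ and $D+D$ are down-sets equal to the closure of their interiors, so they have fibres of positive length over every interior point of their projections.
Hence $f>0$ almost everywhere on $P$, and almost every fibre of $S$ over $\Sigma$ has positive length.

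For $y\in P$, let $[0,h(y)]$ be the fibre of $D+D$.
It is also the fibre of $S$, unless $y\in\{e_1,\dots,e_{n-1}\}$.
Finally, define the compact sets
$$
E:=\{y\in P:h(y)\ge1\},\qquad Q:=\{y\in P:f(y)=\ell(y)\},\qquad C:=\co\bigl(Q\cup\{e_1,\dots,e_{n-1}\}\bigr).
$$
Since $e_n\notin D$, we have $0\notin Q$.
As $0$ is an extreme point of $\Delta$, also $0\notin C$.
Thus $|\Delta\setminus C|>0$.

\subsection*{Step 2: Lowering the top vertex}
We show that
\begin{equation}\label{eq:E}
|E|\le\Lambda|T|.
\end{equation}
For small $\e>0$, let $A_\e:=D\cup V'\cup\{(1-\e)e_n\}$ and $K_\e:=\co(A_\e)$.

\subsubsection*{Step 2-a: The change in the sumset}
We first check that
\begin{equation}\label{eq:hf}
h\le1+f\ \text{ on }E,\qquad h<1+f\ \text{ on }E\setminus Q.
\end{equation}
Let $y\in E$, and write $(y,h(y))=x+x'$ with $x,x'\in D$.
Starting from $x$, move mass $x_j'$ from $n$ to $j$, for each $j=1,\dots,n-1$.
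This is allowed by \eqref{eq:stable}, because the total mass moved is $1-x_0'-x_n'\le x_n$.
We reach the point $(y,h(y)-1+x_0')$, so $f(y)\ge h(y)-1+x_0'$.
By symmetry, the same holds with $x_0$ in place of $x_0'$.
Thus $f(y)\ge h(y)-1$.
Equality forces $x_0=x_0'=0$, and then $h(y)=1+\ell(y)$ and $f(y)=\ell(y)$.
This proves \eqref{eq:hf}.

Up to a finite set, $A_\e+A_\e=S\cup((1-\e)e_n+D)$.
The length of $[0,h]\cup[\lambda,\lambda+f]$ is nondecreasing in $\lambda\ge0$, and it equals $\max\{h,\lambda+f\}$ when $\lambda\le h$.
Hence \eqref{eq:hf} gives
\begin{equation}\label{eq:sumlow}
|A_\e+A_\e|\le N(D)-\int_E\min\{\e,1+f-h\}\,dy=N(D)-\e|E\setminus Q|+o(\e).
\end{equation}

\subsubsection*{Step 2-b: The change in the convex hull}
The set $K_\e$ contains $\Delta\times\{0\}$, the point $(0,1-\e)$, and all points $(c,\ell(c))$ with $c\in C$.
Let $y\in\Delta\setminus C$ be nonzero.
Since $C$ is convex and contains $e_1,\dots,e_{n-1}$, we can write $y=\rho(y)c$, where $0<\rho(y)<1$ and $c$ is the first point of $C$ on the ray through $y$.
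By convexity, $K_\e$ contains the point $\bigl(y,\ell(y)-\e(1-\rho(y))\bigr)$.
The set where $\rho<r$ has measure $r^{n-1}|\Delta\setminus C|$ for $0<r<1$.
Therefore
\begin{equation}\label{eq:hulllow}
0<|T|-|K_\e|\le\e\int_{\Delta\setminus C}(1-\rho)\,dy=\frac\e n|\Delta\setminus C|,
\end{equation}
where the first inequality holds because $e_n\notin K_\e$.

By \eqref{eq:barrier},
$$
|A_\e+A_\e|\ge\Xi(a,|K_\e|)=N(D)-(\Lambda+o(1))\bigl(|T|-|K_\e|\bigr).
$$
Since $|A_\e+A_\e|\le N(D)$, this forces $\Lambda\ge0$.
Comparing with \eqref{eq:sumlow} and \eqref{eq:hulllow}, and letting $\e\to0$, we get
\begin{equation}\label{eq:EC}
|E\setminus C|\le|E\setminus Q|\le\frac\Lambda n|\Delta\setminus C|.
\end{equation}

\subsubsection*{Step 2-c: A correlation inequality}
By \eqref{eq:stable}, the set $E$ is closed under moving mass from $j$ to $i$ for $0\le i<j\le n-1$.
Indeed, $P$ has this property, and a move of a point of $D+D$ can be shared between its two summands.
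Lemma \ref{lem:harris} then gives $|E\setminus C|\ge|E|\,|\Delta\setminus C|/|\Delta|$.
Since $|\Delta\setminus C|>0$ and $|\Delta|=n|T|$, inequality \eqref{eq:E} follows from \eqref{eq:EC}.

\subsection*{Step 3: Removing a wedge}
Set $w:=\int_P\ell\,dy$.
We show that
\begin{equation}\label{eq:wedge}
\int_\Sigma(1+\ell)\,dy+\int_{P\setminus E}\ell\,dy\le Mw+\Lambda|T|.
\end{equation}
For $0<\e<f(0)$, let
$$
A^\e:=\{(y,t)\in D\cup V:t\ge\e\ell(y)\}.
$$
Its convex hull is the simplex with vertices $\e e_n,e_1,\dots,e_n$.
Hence
$$
|\co(A^\e)|=(1-\e)|T|,\qquad |A^\e|=a-\int_P\min\{f,\e\ell\}\,dy=a-\e w+o(\e).
$$
Up to null sets, $A^\e+A^\e$ is contained in $S\cup(e_n+D)$ and misses the following two disjoint subsets of it:
\begin{itemize}
\item the points $(y,t)\in S$ with $t<\e(1+\ell(y))$;
\item the points $(y,1+t)$ with $y\in P\setminus E$ and $0\le t<\min\{f(y),\e\ell(y)\}$.
\end{itemize}
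The first set is missed because all points of $A^\e$ satisfy $t\ge\e\ell(y)$.
The second meets neither $e_n+A^\e$ nor, since $h<1$ outside $E$, the set $S$.
Almost all the fibres involved have positive length, so dominated convergence gives
$$
|A^\e+A^\e|\le N(D)-\e\Bigl(\int_\Sigma(1+\ell)\,dy+\int_{P\setminus E}\ell\,dy\Bigr)+o(\e).
$$
On the other hand, \eqref{eq:barrier} gives $|A^\e+A^\e|\ge N(D)-\e(Mw+\Lambda|T|)+o(\e)$.
This proves \eqref{eq:wedge}.

\subsection*{Step 4: Conclusion of the proof}

\subsubsection*{Step 4-a: The function $f$ is affine}
Let $\lambda:=w/a\ge1$, and define
$$
B:=\{(y,t):y\in P,\ 0\le t\le\ell(y)/\lambda\}.
$$
Then $B\in\D$ and $|B|=a$.
To estimate $N(B)$, stretch the last coordinate by the factor $\lambda$.
The image of $(B+B)\cup(V'+B)$ lies in $\{(y,t):y\in\Sigma,\ 0\le t\le1+\ell(y)\}$.
The image of $e_n+B$ has fibre $[\lambda,\lambda+\ell(y)]$ over $y\in P$, so it adds length at most $\min\{\ell(y),\lambda-1\}$ there.
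Using \eqref{eq:wedge}, \eqref{eq:E} and \eqref{eq:euler}, we obtain
\begin{align*}
\lambda N(B)&\le\int_\Sigma(1+\ell)\,dy+\int_{P\setminus E}\ell\,dy+(\lambda-1)|E|\\
&\le Mw+\lambda\Lambda|T|=\lambda\,\Xi(a,|T|).
\end{align*}
Thus $B\in\D_*$, and so $I_1(D)\le I_1(B)$.
But the Cauchy--Schwarz inequality gives
$$
I_1(D)=\int_P\frac{f^2}{2\ell}\,dy\ge\frac{a^2}{2w}=I_1(B),
$$
with equality only if $f=\ell/\lambda$ almost everywhere on $P$.
Both $D$ and $B$ are the closures of their interiors, so $D=B$.

\subsubsection*{Step 4-b: The base $P$ is all of $\Delta$}
If $y\in P$, then $(y,\ell(y)/\lambda)\in D$.
Moving all the mass from $n$ to $n-1$ shows that $y+\lambda^{-1}\ell(y)e_{n-1}\in P$.
Starting from $y=0$ and iterating, we find that
$$
\bigl(1-(1-\lambda^{-1})^j\bigr)e_{n-1}\in P\qquad\text{for all }j\ge1.
$$
Hence $e_{n-1}\in P$, and \eqref{eq:stable} gives $P=\Delta$.
So $D$ is the simplex in \eqref{eq:example}, with $1+u=\lambda$.
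The computation made there shows that $N(D)=\Theta(a,|T|)>\Xi(a,|T|)$.
This contradicts $D\in\D_*$ and proves Theorem \ref{thm:main}. \qed

\begin{remark}
Let $G\subset\R^{n-1}$ be a convex body and $\phi:G\to\R$ a bounded measurable function, with concave envelope $\co(\phi)$.
Put $(\phi*\phi)(z):=\sup\{\frac12(\phi(x)+\phi(y)):x+y=2z\}$.
Applying \eqref{eq:main} to $\{(x,t):x\in G,\ -R\le t\le\phi(x)\}$ and letting $R\to\infty$ gives
$$
\int_G(\phi*\phi-\phi)\ge\frac n{2^n}\int_G\bigl(\co(\phi)-\phi\bigr),
$$
with an upper integral on the left.
This is the case of two summands of \cite[Conjecture 1.2]{vHST2}, which was proved there for $n\le4$.
\end{remark}

\begin{remark}
The sets \eqref{eq:example} are not the only extremal ones.
Let $D$ be a polytope with two vertices $b,b'$ such that every facet contains at least one of them; a cube with two opposite vertices is an example.
For $0<u<1$ put $q:=b+u(b-b')$.
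Comparing the facet inequalities gives $D\cap(2D-q)=(1-u)D+ub'$.
Comparing the pyramids with apex $q$ and with apex $b'$ over the facets through $b$ gives $|\co(D\cup\{q\})|=(1+u)|D|$.
So $D\cup\{q\}$ gives equality in \eqref{eq:main}.
We have not determined all the cases of equality.
\end{remark}

\appendix
\section{Technical results}

The degree in the first lemma is Kushnirenko's number (see \cite{KK}).
The absence of intermediate fields is a form of the uniform position principle \cite{JHarris}.
We give a proof because we need both facts in positive characteristic.

\begin{lemma}\label{lem:field}
Let $\Omega\subset\Z^n$ be a finite set containing the vertices of a unit cube, and let $K:=\co(\Omega)$.
For every prime $p$, the extension $L/F$ defined in \eqref{eq:fields} is separable of degree $n!|K|$ and has no proper intermediate field.
\end{lemma}

\begin{proof}
\textit{Degree.}
Let $R\subset L[z]$ be the graded $k$-algebra spanned by the monomials $x^vz^j$ with $v\in jK\cap\Z^n$.
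It is finitely generated, has dimension $n+1$, and has fraction field $L(z)$.
Each of its monomials has a power in the subalgebra $R'$ generated by the elements $x^vz$ with $v\in\Omega$.
So $R$ is finite over $R'$.

By Noether normalization, $R'$ is finite over the algebra generated by $n+1$ general elements of degree one.
Here ``general'' refers to a nonempty Zariski open condition defined over $\F_p$, which the indeterminates $c_{iv}$ satisfy.
Thus $R$ is a finite graded module over the polynomial ring $k[\sigma_0z,\dots,\sigma_nz]$.
Its rank is $[L(z):F(\sigma_0z)]=[L:F]$.
It follows that $\#(jK\cap\Z^n)\sim[L:F]\,j^n/n!$ as $j\to\infty$, and so $[L:F]=n!|K|$.

\textit{Separability.}
Choose $v$ with $v,v+e_1,\dots,v+e_n\in\Omega$.
Specializing the coefficients so that $\sigma_0=x^v$ and $\sigma_i=x^{v+e_i}$ gives $t_i=x_i$.
Hence $\det(\partial t_i/\partial x_j)\ne0$, and $L/F$ is separable.

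\textit{Intermediate fields.}
Let $\mathcal Y$ be the $\F_p$-variety of pairs $(c,x)$ with $x_1\cdots x_n\,\sigma_0(x)\ne0$.
The map $(c,x)\mapsto(c,t(x))$ induces the extension $L/F$ on function fields.
So the generic fibre of the fibre square of this map is $\operatorname{Spec}(L\otimes_FL)$.

Off the diagonal, the fibre square consists of the triples $(c,x,x')$ with $(c,x),(c,x')\in\mathcal Y$, $x\ne x'$, and
$$
\sum_{v\in\Omega}c_{iv}\bigl(x^v\sigma_0(x')-(x')^v\sigma_0(x)\bigr)=0,\qquad i=1,\dots,n.
$$
Fix $(c_{0v})_v$, $x$ and $x'$.
The $i$-th equation is linear in $(c_{iv})_v$.
It is nontrivial, since otherwise comparing the exponents $v$ and $v+e_j$ would give $x_j=x_j'$ for all $j$.
The off-diagonal part is therefore a vector bundle over an irreducible variety, and so it is irreducible.
Hence $L\otimes_FL$ has at most two prime ideals.

These ideals correspond to the orbits of the absolute Galois group of $L$ on the $F$-embeddings of $L$ into its algebraic closure.
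A proper intermediate field $F'$ would give at least three orbits: the identity, an orbit of other embeddings that fix $F'$ pointwise, and an orbit of embeddings that do not.
\end{proof}

\begin{lemma}\label{lem:harris}
Let $E,C\subset\Delta$ be compact.
Suppose that $E$ is closed under moving mass from $j$ to $i$ for all $0\le i<j\le n-1$, and that $C$ is convex and contains $e_1,\dots,e_{n-1}$.
Then $|E\cap C|\,|\Delta|\le|E|\,|C|$.
\end{lemma}

\begin{proof}
Put $y_0:=\ell(y)$.
On the interior of $\Delta$ use the coordinates
$$
s_j:=\frac{y_j}{y_0+\dots+y_j}\in(0,1),\qquad j=1,\dots,n-1.
$$
Then $y_j=s_j\prod_{l>j}(1-s_l)$, and Lebesgue measure becomes the product measure $\prod_j(1-s_j)^{j-1}ds_j$.

Changing $s_j$ alone fixes $y_l$ for $l>j$, and multiplies $y_0,\dots,y_{j-1}$ by a common factor.
So decreasing $s_j$ moves mass from $j$ to smaller indices, and preserves $E$.
Increasing $s_j$ replaces $y$ by a convex combination of $y,e_j,\dots,e_{n-1}$, and preserves $C$.
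Under a product probability measure, a decreasing event and an increasing event are nonpositively correlated.
This is Harris's inequality \cite{THarris}, obtained by applying Chebyshev's integral inequality to one variable at a time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKL}
Anderson, D.; K\"uronya, A.; Lozovanu, V.
Okounkov bodies of finitely generated divisors.
\textit{Int. Math. Res. Not.} 2014, no. 9, 2343--2355.

\bibitem{BSZ}
Bachoc, C.; Serra, O.; Z\'emor, G.
Revisiting Kneser's theorem for field extensions.
\textit{Combinatorica} 38 (2018), 759--777.

\bibitem{BL}
Bollob\'as, B.; Leader, I.
Sums in the grid.
\textit{Discrete Math.} 162 (1996), 31--48.

\bibitem{christ}
Christ, M.
Near equality in the Brunn--Minkowski inequality.
arXiv:1207.5062.

\bibitem{FvHT}
Figalli, A.; van Hintum, P.; Tiba, M.
Sharp quantitative stability of the Brunn--Minkowski inequality.
arXiv:2310.20643.

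\bibitem{FJ}
Figalli, A.; Jerison, D.
Quantitative stability for sumsets in $\R^n$.
\textit{J. Eur. Math. Soc.} 17 (2015), 1079--1106.

\bibitem{FJ2}
Figalli, A.; Jerison, D.
A sharp Freiman type estimate for semisums in two and three dimensional Euclidean spaces.
\textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 235--257.

\bibitem{freiman}
Freiman, G. A.
The addition of finite sets. I.
\textit{Izv. Vyssh. Uchebn. Zaved. Mat.} 1959, no. 6, 202--213.

\bibitem{GT}
Green, B.; Tao, T.
Compressions, convex geometry and the Freiman--Bilu theorem.
\textit{Q. J. Math.} 57 (2006), 495--504.

\bibitem{JHarris}
Harris, J.
The genus of space curves.
\textit{Math. Ann.} 249 (1980), 191--204.

\bibitem{THarris}
Harris, T. E.
A lower bound for the critical probability in a certain percolation process.
\textit{Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

\bibitem{HJ}
Hern\'andez, D. J.; Jeffries, J.
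Local Okounkov bodies and limits in prime characteristic.
arXiv:1701.02575.

\bibitem{vHK}
van Hintum, P.; Keevash, P.
The sharp doubling threshold for approximate convexity.
arXiv:2304.01176.

\bibitem{vHST}
van Hintum, P.; Spink, H.; Tiba, M.
Sharp stability of Brunn--Minkowski for homothetic regions.
\textit{J. Eur. Math. Soc.} 24 (2022), 4207--4223.

\bibitem{vHST2}
van Hintum, P.; Spink, H.; Tiba, M.
Sharp $L^1$ inequalities for sup-convolution.
\textit{Discrete Anal.} 2023, Paper No. 7.

\bibitem{HLX}
Hou, X.-D.; Leung, K. H.; Xiang, Q.
A generalization of an addition theorem of Kneser.
\textit{J. Number Theory} 97 (2002), 1--9.

\bibitem{KK}
Kaveh, K.; Khovanskii, A. G.
Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory.
\textit{Ann. of Math.} 176 (2012), 925--978.

\bibitem{kneser}
Kneser, M.
Summenmengen in lokalkompakten abelschen Gruppen.
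\textit{Math. Z.} 66 (1956), 88--110.

\bibitem{LM}
Lazarsfeld, R.; Musta\c{t}\u{a}, M.
Convex bodies associated to linear series.
\textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 783--835.

\bibitem{ruzsa}
Ruzsa, I. Z.
Diameter of sets and measure of sumsets.
\textit{Monatsh. Math.} 112 (1991), 323--328.

\bibitem{seppanen}
Sepp\"anen, H.
Okounkov bodies for ample line bundles.
arXiv:1007.1915.

\end{thebibliography}
\end{document}
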